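\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\numberwithin{equation}{section}

\newcommand{\vs}{\vspace{0.2cm}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}

\begin{document}
\title[K\"ahler C-spaces and symmetric powers]{A characterization of K\"ahler C-spaces by symmetric powers of the tangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a projective manifold is a K\"ahler C-space if and only if its tangent bundle is big and has a symmetric power generated by global sections. This establishes the generalized Hartshorne conjecture, in all dimensions and for any second Betti number, for tangent bundles that are big and semiample in this sense.
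\end{abstract}
\maketitle

\section{Introduction}

A K\"ahler C-space is a compact simply-connected homogeneous K\"ahler manifold, or equivalently a quotient of a semisimple complex Lie group by a parabolic subgroup. It is an old problem to recognize these spaces by a positivity property of the tangent bundle. The theorems of Mori \cite{Mori} and Mok \cite{Mok} do this for projective space and for the Hermitian symmetric spaces.

\vs

Li, Wu and Zheng \cite{LWZ} proposed nonnegative quadratic bisectional curvature as a condition that might reach all C-spaces with $b_2=1$. Chau and Tam \cite{CT} found that the canonical metrics of some of these spaces do not satisfy it. Ni and Zheng \cite{NZ} then turned to the cross quadratic bisectional curvature, but Li and Petersen \cite{LP} have shown that the proposed conditions also hold on some non-homogeneous manifolds. The motivation for this line of work is the generalized Hartshorne conjecture \cite{CP}.

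\vs

\noindent {\bf Conjecture (Campana-Peternell).} {\em A Fano manifold with nef tangent bundle is a K\"ahler C-space.}

\vs

The conjecture is known in dimension at most five (see \cite{Kan} and the survey \cite{MOSWW}), and a proof in dimension six has recently appeared \cite{OA2}. When $T_X$ is big as well as nef, the total space of $T^*X$ is a symplectic resolution of an affine cone, and the conjecture takes the form recorded by Kaledin \cite{K2}: this should happen only for C-spaces. The closest earlier result in arbitrary dimension is the following \cite{SW}.

\vs

\noindent {\bf Theorem (Sol\'a Conde-Wi\'sniewski).} {\em A projective manifold whose tangent bundle is big and $1$-ample is homogeneous.}

\vs

Here $1$-ampleness forces the fibers of the resolution, apart from the zero section, to have dimension at most one. Only a few C-spaces satisfy this.

\vs

Hartshorne defined ampleness of a vector bundle through the global generation of its symmetric powers. In this paper we treat the corresponding semipositive condition, which every C-space satisfies. Recall that a vector bundle is {\em big} if its tautological line bundle is big.

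\vs

\noindent {\bf Main Theorem.} {\em Let $X$ be a projective manifold with big tangent bundle. If $S^mT_X$ is generated by global sections for some $m\geq 1$, then $X$ is biholomorphic to a K\"ahler C-space.}

\vs

The converse is classical, with $m=1$. The content of the theorem is that symmetric tensors of high degree force the existence of a transitive Lie algebra of vector fields. Nothing is assumed about the dimension, the Betti numbers or the rational curves of $X$. In symplectic terms, if $T^*X\to Y$ is a projective symplectic resolution of an affine variety and $T^*X$ embeds in $X\times Y$ away from the zero section, then $X$ is a C-space.

\vs

The theorem falls short of the full conjecture in two ways. We assume bigness. Also, nefness and bigness make the tautological line bundle semiample, but this is weaker than the global generation of some $S^mT_X$. Apart from nefness, the extra strength is used only through Lemma \ref{sub}.

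\vs

The proof relies on two recent theorems, both available as preprints. One is the homogeneity of contact Fano manifolds, due to OpenAI \cite{OA1} and Hu-Liu-Wan \cite{HLW}. The other is the description of symplectic singularities as hyperk\"ahler cones, due to Xu-Zhuang \cite{XZ} and Odaka \cite{O}, following Namikawa-Odaka \cite{NO}.

\vs

The first theorem identifies a minimal symplectic leaf of $Y$ with the cone over a homogeneous contact manifold $Z$. The second, supplemented in \S 2, produces a canonical manifold $W\subset X\times Z$ that is smooth over both factors (\S 3). The main step is to lift the group of $Z$ to $W$. For this we embed the adjoint bundle of $W\to Z$, factor by factor, in a sheaf of functions on the conormal bundle of $W$ (\S 4), and show that this makes it homogeneous (\S 5). The factors that do not embed are dealt with in \S 6, where we split a C-space off $X$. Rational curves transverse to the contact structure are central in \cite{OA1} and \cite{HLW}, and they play a different role in \S 5.

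\section{The weights of a symplectic singularity}

We use the following result of \cite{XZ} and \cite[Corollary 1.3 and \S 4]{O}.

\begin{thm}\label{cone}
Let $y$ be a point of a symplectic variety. The formal germ at $y$, with its symplectic form, is isomorphic to the germ at the vertex of an affine symplectic variety $(C,\sigma)$ with the following properties.

\textup{(1)} A torus $T$ acts on $C$, and a Reeb vector $\xi$ generating $T$ gives positive real weights to the functions vanishing at the vertex. The form $\sigma$ has weight $2$. The weight filtration is that of the valuation $v_y$ minimizing the normalized volume.

\textup{(2)} The smooth locus of $C$ carries a hyperk\"ahler cone metric $g$, which is a weak Ricci-flat K\"ahler cone metric with Reeb field $\xi$. Its potential $r^2$ is comparable to $\sum |f_i|^{2/w_i}$, where the $f_i$ are homogeneous generators of $\C[C]$ of weights $w_i$.
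\end{thm}

The valuation $v_y$ is unique \cite{XZ0} and depends only on the completed local ring. So it is preserved by all isomorphisms of germs.

Namikawa and Odaka \cite{NO} conjectured that $T$ has rank one, and proved this for isolated singularities and in some other cases. We need the following precise form in general, so we include a proof.

\begin{prop}\label{int}
All weights of $\C[C]$ are integers.
\end{prop}

\begin{proof}
Let $\Sigma$ be the set $\{r=1\}$ in the smooth locus; it has finite volume. Let $I,J,K$ be the complex structures, and let $\xi_1=\xi,\xi_2,\xi_3$ be the images of $r\partial_r$ under them. These are Killing fields tangent to $\Sigma$, with the commutation relations of $\mathfrak{su}(2)$. The difficulty is that $\xi_2$ and $\xi_3$ are not known to be complete.

\vs

{\em Step 1: $T$ has rank one.} The holomorphic form $\omega_J+i\omega_K$ has weight $2$, so it is an eigenvector of $T$, with a character $\chi$. Let $\eta$ be an element of the Lie algebra of the compact torus with $\chi(\eta)=0$. Then $\eta$ is a triholomorphic Killing field, and it commutes with the $\xi_a$. Put $\mu_a=g(\eta,\xi_a)$. The function $\mu_2+i\mu_3$ is holomorphic, hence bounded on $\Sigma$.

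The function $\mu_1$ is the $\eta$-component of the moment map of $T$. On a $T$-orbit this moment map is, up to a constant, the gradient of the convex function $r^2$ of the logarithmic coordinates. By the comparison in Theorem \ref{cone}(2), the closure of the moment image of $\Sigma$ is therefore the polytope $\Pi$ cut out of the weight cone by the equation $\xi=1$. In particular $\mu_1$ is bounded.

The field $\xi_2$ rotates the pair $(\mu_1,\mu_3)$. The singular set is analytic and $r^2$ is a locally bounded plurisubharmonic function. So the Chern-Levine-Nirenberg inequality gives the usual $\log\log$ cut-off functions, whose gradients tend to zero in $L^2$. Hence the integral of $\xi_2\big(P(\mu_1,\mu_3)\big)$ over $\Sigma$ vanishes for every polynomial $P$. The joint distribution of $\mu_1$ and $\mu_3$ is thus invariant under rotations, which gives $\max_\Pi\eta=-\min_\Pi\eta$.

It follows that $\Pi$ is symmetric about $\chi/2$. Suppose that $T$ has rank at least two. Then each extremal integral vector $u$ of the weight cone has a linearly independent partner $u'$ with
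$$\frac{u}{\langle u,\xi\rangle}+\frac{u'}{\langle u',\xi\rangle}=\chi .$$
So every $\langle u,\xi\rangle$ is rational. Then $\xi$ is rational, and it cannot generate $T$.

\vs

{\em Step 2: an integration by parts.} The metric now descends to a weak K\"ahler-Einstein metric $\omega$ on a klt log Fano pair with underlying variety $V=\Proj\C[C]$. Embed $V$ by a basis $t_j$ of the functions of a sufficiently divisible weight, and let $\omega_0$ be the Fubini-Study form. By \cite{CCH}, weak K\"ahler-Einstein metrics on klt pairs are K\"ahler currents, so $\omega\geq\varepsilon\omega_0$. We may assume that some of the $t_j$, which we call $s_i$, cut out the singular locus of $C$ away from the vertex. Put
$$\psi=\log\Big(\sum|s_i|^2\Big/\sum|t_j|^2\Big)\leq 0 .$$
This is a $\xi_1$-invariant function on $\Sigma$. The sets $\{\psi\geq -t\}$ are compact, and $e^\psi$ is Lipschitz.

On a log resolution of the ideal $(s_i)$, the current $dd^c\psi+\omega_0$ is the sum of a smooth semipositive form and a divisor. This divisor is exceptional over $V$, because $C$ is normal. As $\omega$ has bounded potentials, we conclude that $\Delta\psi$ is integrable on $\Sigma$ and $\int_\Sigma\Delta\psi=0$. By the divergence theorem, $\int_{\psi=-t}|\nabla\psi|\to0$ as $t\to\infty$ through regular values. The coarea formula then gives
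\begin{equation}\label{flux}
\int_{t\leq-\psi\leq 2t}|\nabla\psi|^2=o(t).
\end{equation}

Let $\Delta'=\xi_2^2+\xi_3^2$. On a $\xi_1$-invariant function, this is the complex Hessian in the direction of the complex line spanned by $\xi_2,\xi_3$. Since $dd^c\psi\geq-\omega/\varepsilon$, we have $-c\leq\Delta'\psi\leq\Delta\psi+c$. So $\Delta'\psi$ is integrable.

We claim that {\em a smooth function $u$ on $\Sigma$ with $0\leq u\leq c(1-\psi)$ and $\Delta'u\geq0$ satisfies $\Delta'u=0$.} Let $\phi_t=\phi(-\psi/t)$, where $\phi\geq0$ equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Then
$$\int\phi_t\,\Delta'u=\int u\,\Delta'\phi_t\leq\frac{c'}{t}\int_{t\leq-\psi\leq2t}|\nabla\psi|^2+c'\int_{-\psi\geq t}|\Delta'\psi| .$$
The right hand side tends to zero by \eqref{flux}, and the claim follows.

\vs

{\em Step 3.} The fields $r\partial_r,\xi_1,\xi_2,\xi_3$ span a foliation with flat, totally geodesic, complex leaves. Each leaf is locally an open subset of $\C^2\setminus\{0\}$, with $r\partial_r$ as its Euler field. Let $f\neq0$ be a function of weight $k$, and fix an integer $j>k$. Let $\nabla^jf$ be the $j$-th derivative of $f$ along the leaves, and put $N=r^{2(j-k)}|\nabla^jf|^2$.

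On a leaf, $\log N$ is the sum of a plurisubharmonic function and $(j-k)\log r^2$. Hence $u=\log(1+N)$ satisfies $\Delta'u\geq0$, with strict inequality wherever $N>0$. Since $e^\psi$ is Lipschitz, the leaf through $x\in\Sigma$ contains a flat ball of radius $ce^{\psi(x)}$ about $x$. The Cauchy estimates then give $u\leq c(1-\psi)$. By Step 2, $N=0$. So $f$ is a polynomial on each leaf, and $k$ is an integer.
\end{proof}

\begin{prop}\label{slice}
Suppose that the symplectic leaf through $y$ has dimension $2d$. Then $C=\C^{2d}\times S$ as a Poisson variety, where $\C^{2d}$ has weight one and
$$S=\Spec A,\qquad A=\C\oplus A_2\oplus A_3\oplus\cdots .$$
The bracket has weight $-2$, and $A_2$ is the Lie algebra of a reductive group of graded automorphisms of $A$.
\end{prop}

\begin{proof}
Suppose that a function of weight one commutes with all functions of weight one. Its Hamiltonian flow fixes the vertex and lowers weights, but it must preserve $v_y$. So the function is zero. Thus the bracket is nondegenerate in weight one, and $\C[C]$ is the tensor product of the algebra generated in weight one and its centralizer $A$.

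The connected group $\Gamma$ of graded automorphisms of $\C[C]$ is reductive, by Matsushima's theorem for weak K\"ahler-Einstein metrics \cite{BBEGZ}. Let $\Omega$ be the space of closed $2$-forms of weight $2$ on the smooth locus. The symplectic ones form the complement $\Omega^\circ$ of a hypersurface. Any $\tau\in\Omega$ is $d\gamma$ for a $1$-form $\gamma$ of weight $2$. If $\sigma'\in\Omega^\circ$, the vector field $\sigma'$-dual to $\gamma$ has weight zero, and the Lie derivative of $\sigma'$ along it is $\tau$.

So all $\Gamma$-orbits in $\Omega^\circ$ are open, and $\Omega^\circ$ is a single orbit. It is affine, so the stabilizer of $\sigma$ is reductive. The Lie algebra of this stabilizer consists of the Hamiltonians of weight $2$, that is, it equals $\mathfrak{sp}_{2d}\oplus A_2$.
\end{proof}

\section{A minimal leaf of the cotangent bundle}

From now on $X$ satisfies the hypotheses of the Main Theorem and has dimension $n\geq1$. Let $M$ be the total space of $T^*X$, with Liouville form $\lambda$ and symplectic form $\sigma=d\lambda$. The word {\em degree} will refer to the dilations of $M$, and the word {\em weight} to Proposition \ref{slice}.

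Put $\PP=(M\setminus X)/\C^*$, and let $L$ be its tautological line bundle. The ring of regular functions on $M$ is
$$R=\bigoplus_j H^0(\PP,L^j)=\bigoplus_jH^0(X,S^jT_X).$$
The bundle $L$ is nef and big, and $-K_\PP=nL$. So $\PP$ and $X$ are simply-connected. By the base point free theorem, $L$ is pulled back from an ample line bundle on $\Proj R$. Hence $Y=\Spec R$ is a symplectic variety, and $\pi:M\to Y$ is a projective symplectic resolution with $\pi^{-1}(0)=X$. Moreover $\C^*$ acts freely on $Y\setminus\{0\}$.

We recall three facts from \cite[Theorem 2.3, Lemmas 2.9 and 2.11]{K}. They hold for any projective symplectic resolution.
\begin{itemize}
\item[(K1)] $Y$ has finitely many symplectic leaves, and its irreducible Poisson subvarieties are their closures.
\item[(K2)] The fibers of $\pi$ over a leaf of dimension $2a$ have dimension at most $n-a$.
\item[(K3)] If an irreducible variety maps to $M$, the rank of the pull-back of $\sigma$ is at most the dimension of its image in $Y$.
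\end{itemize}

A holomorphic function $h$ near a point of $Y$ has a Hamiltonian field $V_h$, defined on a neighborhood of the whole fiber in $M$. We call the flows of these fields {\em Hamiltonian flows}. They act transitively along each leaf.

\begin{lemma}\label{sub}
The map $\PP\to X\times\Proj R$ is a closed embedding. A submanifold of $M\setminus X$ invariant under the Hamiltonian flows maps submersively to $X$.
\end{lemma}

\begin{proof}
Every homogeneous polynomial of degree $m$ on $T_x^*X$ extends to an element $h$ of $R$. This gives the first statement. For the second, note that the projection of $V_h(\zeta)$ to $T_xX$ is the differential of $h|_{T^*_xX}$ at $\zeta$.
\end{proof}

Choose a leaf $\cO$ that is minimal among the leaves other than $\{0\}$, and write $\dim\cO=2d$. Since $\C^*$ acts freely, $Z=\cO/\C^*$ is a projective manifold. It has a contact distribution $D$, and its contact line bundle is $L$, which is ample on $Z$. We identify $\cO$ with the set of nonzero covectors in $T^*Z$ that annihilate $D$.

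\begin{thm}[\cite{OA1}, \cite{HLW}]
A contact Fano manifold is isomorphic, with its contact structure, to the projectivized minimal nilpotent orbit of a simple Lie algebra.
\end{thm}

So $\cO$ is the minimal nilpotent orbit of a simple Lie algebra $\g$, and $Z=G/P$ with $G$ simply-connected. Fix a Borel subgroup $B\subset P$ and a maximal torus in it, and let $\theta$ be the highest root. The coroot $\theta^\vee$ grades $\g$ as $\g_{-2}\oplus\cdots\oplus\g_2$. The unipotent radical $U$ of $P$ has Lie algebra $\g_1\oplus\g_2$. At the base point, $T^*Z=\g_1\oplus\g_2$, $L^{-1}=\g_2$ and $D^*=(\g_1\oplus\g_2)/\g_2$.

\vs

Apply Proposition \ref{slice} at a point $p\in\cO$. Vector fields lift to $M$, because reflexive $1$-forms do \cite{GKKP}. Hence the completion of $M$ along $\pi^{-1}(p)$ is that of $\C^{2d}\times\widetilde S$, where $\widetilde S\to S$ is a symplectic resolution equivariant for the weight action.

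Let $F$ be the component of the fixed locus in $\widetilde S$ that attracts the general point. It is a connected projective manifold, and its normal weights are positive integers. Since $\sigma$ pairs the weights $k$ and $2-k$, the normal weights are $1$ and $2$. So near a point of $F$ there are homogeneous coordinates $(f,z,\eta)$ of weights $0,1,2$ such that
\begin{equation}\label{coord}
F=\{z=\eta=0\},\qquad (TF)^\perp=\{d\eta=0\}\ \text{ along }F .
\end{equation}
An element of $A_k$ is weighted homogeneous of weight $k$ in $(z,\eta)$.

The submanifold $F_p=\{0\}\times F$ of $M$ is the center of the valuation $v_p$, so it is intrinsic. The union $\widehat W=\bigcup_{p\in\cO}F_p$ is therefore invariant under dilations and Hamiltonian flows, and these flows make it a locally trivial bundle over $\cO$. Put $W=\widehat W/\C^*$. By Lemma \ref{sub}, $W$ is a closed submanifold of $X\times Z$ and both projections
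$$X\xleftarrow{\ q\ }W\xrightarrow{\ \rho\ }Z$$
are smooth. The fibers $W_x\subset Z$ of $q$ are connected, as $X$ is simply-connected.

On $\widehat W$ the form $\sigma$ is pulled back from $\cO$. Contracting with the generator of the dilations, we see that the same is true of $\lambda$. In particular each $W_x$ is tangent to $D$, so $W_x\neq Z$. We write $\cS=(TF)^\perp/T\widehat W$ for the part of weight one in the normal bundle of $\widehat W$.

\vs

Let $\mathcal J$ be the ideal of $\cO$ in $Y$. The Poisson bracket makes the part of degree one in $\mathcal J/\mathcal J^2$ a bundle of Lie algebras on $Z$, with fiber $A_+/A_+^2$. The image of $A_{\geq3}$ is determined by $v_p$. Dividing by it, we obtain a locally trivial bundle $\fk$ of reductive Lie algebras with fiber $A_2$. Since $Z$ is simply-connected, each simple factor of $A_2$ defines a subbundle of $\fk$, which we call a {\em simple factor} of $\fk$.

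Let $K\subset\operatorname{Aut}(F)$ be the connected reductive group generated by $A_2$. Consider a vector field on the germ $(Y,p)$ that vanishes at $p$ and rescales $\sigma$. It is the sum of a Hamiltonian field and a multiple of the grading field, so it acts on $F$ through $A_2$. Therefore the dilations and Hamiltonian flows reduce the structure group of $\rho$ to a group with identity component $K$, and hence to $K$ itself. The adjoint bundle of this reduction is a quotient of $\fk$.

\section{The conormal bundle of $W$}

We begin with a version of Steinberg's dimension count.

\begin{lemma}\label{dim}
Let $Q\subset G$ be a parabolic subgroup, $n_1=\dim G/Q$, and let $\mu:T^*(G/Q)\to\g^*$ be the moment map. Let $\Lambda\subset M\times T^*(G/Q)$ be an irreducible closed subvariety of dimension $n+n_1$. Suppose that the closure $V$ of its image in $Y\times\g^*$ is finite over both factors.

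Then $\dim V=2a$ is even, and $V$ maps onto the closure of a leaf of $Y$. The closure of the image of $\Lambda$ in $T^*(G/Q)$ is $G$-stable, of dimension $n_1+a$.
\end{lemma}

\begin{proof}
The general point of $V$ lies over a leaf of dimension $2a\geq\dim V$ and over a nilpotent orbit of dimension $2a_1\geq\dim V$. By (K2) and the semismallness of $\mu$,
$$n+n_1\leq\dim V+(n-a)+(n_1-a_1).$$
So $\dim V=2a=2a_1$, and the general fiber of $\Lambda\to V$ has the largest possible dimension. The image of $\Lambda$ in $T^*(G/Q)$ then has dimension $n_1+a$. Its closure is therefore the closure of a component of the preimage of the nilpotent orbit, and so is $G$-stable.
\end{proof}

Let $\cB$ be the total space of the bundle of covectors on $W$ that annihilate the fibers of both $q$ and $\rho$. This is the conormal bundle of $W$ in $X\times Z$. Such a covector comes from a unique covector on $X$ and from a unique covector on $Z$. So we have proper maps
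$$M\xleftarrow{\ \alpha\ }\cB\xrightarrow{\ \beta\ }T^*Z,\qquad\alpha^*\sigma=\beta^*\sigma_Z,$$
which embed $\cB$ as a Lagrangian submanifold for $\sigma-\sigma_Z$. Since $\lambda|_{\widehat W}$ comes from $\cO$, the manifold $\widehat W$ lies in $\cB$. On it, $\alpha$ is the inclusion and $\beta$ is the projection to $\cO\subset T^*Z$.

The normal bundle of $\cO$ in $T^*Z$ is $D^*$, and it is symplectic. The normal bundle of $\widehat W$ in $\cB$ is the pull-back of the subbundle
$$E\subset\rho^*D^*,\qquad E_{(x,z)}=\text{the annihilator of }T_zW_x .$$

The variety $\cB$ is proper over each of the affine varieties $Y$ and $\g^*$, so Lemma \ref{dim} applies to it. Thus $Y_1=\pi\alpha(\cB)$ is the closure of a leaf of some dimension $2a$, and $\beta(\cB)$ is $G$-stable, with fibers of dimension $a$ over $Z$. These fibers are invariant under translation by the contact form. We conclude that
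\begin{equation}\label{C}
\text{\em the image of $E$ in $D^*$ is $G\times_P\mathcal C$ for a cone $\mathcal C$ of dimension $a-1$.}
\end{equation}

\begin{prop}\label{kappa}
For $h\in\mathcal J$, the function $h\circ\alpha$ vanishes to second order along $\widehat W$. Its quadratic term defines a map of sheaves on $Z$
$$\kappa:\fk\longrightarrow\rho_*(S^2E^*\otimes L^{-1}).$$
For each $p\in\cO$, the elements of $A_2$ whose quadratic term vanishes on $F_p$ form an ideal. If $h\in A_2$ lies in this ideal, then $h\circ\alpha$ vanishes on the formal neighborhood of $F_p$ in $\cB$.
\end{prop}

\begin{proof}
The map $\beta$ contracts the fibers $F_p$, and $\alpha^*\sigma=\beta^*\sigma_Z$. So along $\widehat W$ the image of $d\alpha$ lies in $(TF)^\perp$. By \eqref{coord}, the functions $z\circ\alpha$ vanish to first order along $\widehat W$, and the functions $\eta\circ\alpha$ vanish to second order. An element of $A_k$ thus vanishes to order at least $k$. This proves the first statement and shows that $\kappa$ is well defined.

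Let $\cB'=\alpha^{-1}(\{0\}\times\widetilde S)$. It is a formal submanifold of $\cB$, transverse to $\widehat W$, in which $F=F_p$ has normal bundle $E_F=E|_F$. Rescale the normal directions of $\cB'$, and rescale $\widetilde S$ by its weight action. By the orders of vanishing just found, $\alpha$ has a limit $\alpha_0:E_F\to\widetilde S$. For $h\in A_k$, the function $h\circ\alpha_0$ is the term of order $k$ in $h\circ\alpha$. In particular $\kappa(h)=h\circ\alpha_0$ for $h\in A_2$.

Along $F$, the tangent space of $\cB'$ is orthogonal to the directions of $\C^{2d}$ in $\widehat W$. So $d\beta$ maps it into $(T_p\cO)^\perp\cong D^*_p$. Take Darboux coordinates on $T^*Z$ adapted to $\cO$. The coordinates along $\cO$ then vanish to second order on $\cB'$. Comparing the terms of order two in $\alpha^*\sigma=\beta^*\sigma_Z$, we find that $\alpha_0^*\sigma$ is the pull-back of the symplectic form of $D_p^*$ by the map $E_F\to D^*_p$.

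The image of this map has dimension $a-1$ by \eqref{C}, while $\dim D_p^*=2d-2$. So $\alpha_0^*\sigma$ has rank at least $2(a-1)-(2d-2)=2a-2d$. By (K3), the image of $E_F$ in $S$ has dimension at least $2a-2d$.

The formal germ of $Y_1$ at $p$ is that of $\C^{2d}\times S_1$, where $S_1$ is a union of leaf closures of dimension $2a-2d$. The functions on the formal neighborhood of $F$ in $\cB$ form a domain. So this neighborhood maps into $\C^{2d}\times S_2$ for one component $S_2$ of $S_1$. Then $E_F$ maps into $S_2$, and by the dimension estimate it dominates $S_2$. Hence $h\in A_2$ satisfies $h\circ\alpha_0=0$ exactly when $h$ lies in the ideal of $S_2$. This is a Poisson ideal, and both remaining statements follow.
\end{proof}

Thus on each simple factor of $\fk$, the map $\kappa$ is either zero or injective at the general point of $Z$. Let $\fa$ be the sum of the simple factors on which $\kappa$ is zero. Let $H$ be the corresponding connected normal subgroup of $K$.

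\begin{lemma}\label{triv}
The subbundle $E_F\subset F\times D_p^*$ is invariant under $H$, acting trivially on $D_p^*$. The map $E_F\to\cS|_F$ induced by $d\alpha$ is surjective and $\fa_p$-equivariant.
\end{lemma}

\begin{proof}
For $h\in\fa_p$, the function $h\circ\alpha$ vanishes formally near $F$. Since $\cB$ is Lagrangian, the vector field $(V_h,0)$ on $M\times T^*Z$ is tangent to $\cB$ there. Its action on the normal bundle of $\widehat W$ gives the invariance and the equivariance.

Since $\widehat W\to X$ is a submersion, $TM$ is the sum of $T\widehat W$ and the vertical space $T^*_xX$. So the vertical vectors in $(TF)^\perp$ map onto $\cS$. These vertical vectors form the fiber of $\cB$, which proves the surjectivity.
\end{proof}

\section{Homogeneity of the simple factors}

Let $e,f\in\cO\subset\g$ have nonzero Killing pairing. They generate a subalgebra conjugate to the $\mathfrak{sl}_2$ of the root $\theta$. The orbit of $[e]$ under the corresponding group is a smooth rational curve through $[e]$ and $[f]$, which we call a {\em conic}. Suppose that $U$ and $\theta^\vee$ act trivially on the fiber of a homogeneous vector bundle on $Z$. Then the bundle is trivial on every conic, and its constant sections there are invariant under the $SL_2$ of the conic.

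\begin{prop}\label{hom}
Let $\fk_0$ be a simple factor of $\fk$ not contained in $\fa$. Then the action of $G$ on $Z$ lifts to an action on $\fk_0$ preserving the Lie bracket, and $U$ acts trivially on the fiber over the base point.
\end{prop}

\begin{proof}
Let $\widetilde{\mathcal C}$ be the normalization of the cone $\mathcal C$ in \eqref{C}. Let $\cH_j$ be the homogeneous bundle whose fiber is the space of functions of degree $2j$ on $\widetilde{\mathcal C}$, tensored with $L^{-j}$. Both $U$ and $\theta^\vee$ act trivially on this fiber.

The total space of $E$ is irreducible and maps properly onto $G\times_P\widetilde{\mathcal C}$. Let $\delta$ be the degree of the finite part of the Stein factorization of this map. For a local section $h$ of $\fk_0$, the function $\kappa(h)$ on $E$ has a characteristic polynomial of degree $\delta$ over $G\times_P\widetilde{\mathcal C}$. By normality its coefficients are regular. They define a morphism of total spaces over $Z$
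$$\chi:\fk_0\longrightarrow\cH=\cH_1\oplus\cdots\oplus\cH_\delta,$$
whose $j$-th component is homogeneous of degree $j$ on the fibers. The roots of the characteristic polynomial are the values of $\kappa(h)$, so $\chi(h)=0$ only if $\kappa(h)=0$. Hence $\chi$ is finite over the open set $Z^\circ$ where $\kappa$ is injective on $\fk_0$.

Let $\Gamma$ be a conic meeting $Z^\circ$. Suppose that a section $h$ of $\fk_0|_\Gamma$ vanishes at some point. Then $\chi(h)$ is a section of a trivial bundle with a zero, so $\chi(h)=0$ and $h=0$. Thus $\fk_0|_\Gamma$ has no summand of positive degree. Its degree is zero, because of the Killing form, so $\fk_0|_\Gamma$ is trivial. The map $\chi$ sends its constant sections to constant sections of $\cH|_\Gamma$.

For $f\in\cO$, let $Z_f$ be the open set of points $[e]$ such that $e$ pairs nontrivially with $f$ and the conic through $[e]$ and $[f]$ meets $Z^\circ$. The orbits of the vector field $f$ in $Z_f$ are these conics, with $[f]$ removed. The trivializations along them lift $f$ to a holomorphic, fiberwise linear vector field $\tilde f$ on $\fk_0|_{Z_f}$. The map $\chi$ carries $\tilde f$ to the vector field of $f$ on $\cH$.

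Since $\cO$ spans $\g$, the closure of the image of $\chi$ is $G$-stable. The map $\chi$ is generically \'etale onto it. So each $v\in\g$ has a unique rational lift to $\fk_0$. These lifts form a Lie algebra homomorphism, and the lift of $f\in\cO$ agrees with $\tilde f$.

For any $z\in Z$, the elements $f$ with $z\in Z_f$ form a nonempty open subset of $\cO$, so they span $\g$. Hence all the lifts are holomorphic and fiberwise linear near $z$, and $G$ acts on $\fk_0$. The bracket is constant along each conic that meets $Z^\circ$, so it is $G$-invariant. The $SL_2$ of such a conic fixes the constant sections, so $\theta^\vee$ acts trivially on the fiber. The Lie algebra of $U$ has positive $\theta^\vee$-weights, so $U$ acts trivially too.
\end{proof}

\section{Splitting off a K\"ahler C-space}

We first divide by the group $H$. As $H$ is normal in $K$, its orbits in $W$ are well defined.

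\begin{lemma}\label{fib}
There is a smooth fibration $\tau:X\to X_1$ onto a projective manifold such that each $H$-orbit in $W$ maps isomorphically onto a fiber of $\tau$. The fibers are isomorphic to a flag manifold $F_1$ of $H$, possibly a point.
\end{lemma}

\begin{proof}
For $z\in Z$, view $F_z=\rho^{-1}(z)$ as the submanifold $\{x:z\in W_x\}$ of $X$. Write $H_z$ for the copy of $H$ acting on it. By Lemma \ref{triv}, the space $T_zW_x$ is constant as $x$ varies in the closure of an $H_z$-orbit. The $k$-jets at $z$ of submanifolds with a given tangent space form an affine variety, and the orbit closure is compact and connected. So all jets of $W_x$ are constant there, and $W_x$ itself is constant.

Fix $x$, and let $\Phi$ be the connected component through $x$ of $\{x':W_{x'}=W_x\}$. For each $z\in W_x$, this is a compact $H_z$-stable subvariety of $F_z$. So a simple factor $\fk_0$ of $\fa$ gives a map from $\fk_0|_{W_x}$ to the trivial bundle with fiber $H^0(\Phi,T_X|_\Phi)$. At each point this map is zero or injective. Since $\det\fk_0$ is trivial, its top exterior power is constant, and so is its image. Hence the orbit $H_z\cdot x$ does not depend on $z\in W_x$.

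Choose a closed $K$-orbit in $F$. The $H$-orbits in it are all isomorphic to one flag manifold $F_1$. The associated subbundle of $\widehat W$ is invariant under the Hamiltonian flows, so it maps onto $X$ by Lemma \ref{sub}. Therefore every orbit $H_z\cdot x$ is isomorphic to $F_1$. These orbits form a holomorphic foliation of $X$ with compact simply-connected leaves, so they are the fibers of a smooth fibration. The base maps finitely to the Chow variety of $X$, so it is projective.
\end{proof}

The manifold $X_1$ is simply-connected and has nef tangent bundle. Let $W_1\subset X_1\times Z$ be the image of $W$. It is smooth over both factors, with connected fibers, and $W_1\to Z$ has structure group $K/H$.

Up to isogeny, $K/H$ is the product of a torus and of adjoint groups whose bundles are homogeneous by Proposition \ref{hom}. Line bundles on $Z$ are homogeneous as well. So $G$ acts on $W_1$ over $Z$, and $U$ acts trivially on the fiber over the base point. By Blanchard's lemma the action descends to $X_1$. It is nontrivial there, since $W_x\neq Z$.

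\begin{lemma}\label{prod}
There is an equivariant isomorphism $X_1\cong G/Q\times X'$, where $Q\neq G$ is parabolic and $G$ acts trivially on $X'$.
\end{lemma}

\begin{proof}
Let $F'$ be the fiber of $W_1$ over the base point of $Z$. Consider the component of the fixed locus of $\theta^\vee$ in $F'$ along which all weights are nonnegative. It is $B$-stable, since $U$ acts trivially on $F'$. Choose a $B$-fixed point $b$ in it, and let $x\in X_1$ be its image, with stabilizer $Q$.

The normal space $N$ of the orbit $G\cdot x$ at $x$ is a quotient of $T_bF'$. So $U$ acts trivially on $N$, and each weight $\nu$ of $N$ satisfies $\langle\nu,\theta^\vee\rangle\geq0$.

The bundle $G\times_BN$ is nef, being a quotient of the pull-back of $T_{X_1}$. For a root $\gamma$ of $U$, restrict it to the curve in $G/B$ defined by $\gamma$. There it splits into line bundles of degrees $-\langle\nu,\gamma^\vee\rangle$. Hence $\langle\nu,\gamma^\vee\rangle\leq0$ for all roots $\gamma$ of $U$, and in particular $\langle\nu,\theta^\vee\rangle=0$.

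If $\gamma\neq\theta$ is a root of $U$, then so is $\gamma'=-s_\theta\gamma$, and $\langle\nu,\gamma'^\vee\rangle=-\langle\nu,\gamma^\vee\rangle$. So $\nu$ vanishes on the coroots of all roots of $U$. These span the Cartan subalgebra, and $\nu=0$.

Let $X'$ be the component through $x$ of the fixed locus of the maximal torus. It has dimension $\dim N$, and its normal weights are negative roots. So the vector fields of the positive roots vanish along $X'$, and $B$ fixes $X'$ pointwise. In an equivariant projective embedding, the points of $X'$ are highest weight lines, all of the same weight. So they all have stabilizer $Q$. The map $G/Q\times X'\to X_1$ is therefore \'etale, and it is an isomorphism because $X_1$ is simply-connected.
\end{proof}

It remains to show that $\tau$ is trivial in the direction of $G/Q$. Let $M_1=\tau^*T^*X_1\subset M$. This is a coisotropic submanifold containing $\widehat W$, and its characteristic leaves are the fibers of $M_1\to T^*X_1$. Let $\mathcal I\subset R$ be its ideal. For $h\in\mathcal I$, the field $V_h$ restricts on $M_1$ to a section of $T_{X/X_1}$.

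Let $Y^\circ$ be the set of $y\in Y$ such that these sections generate $T_{X/X_1}$ along $\pi^{-1}(y)\cap M_1$. It is open, since $\pi$ is proper. Near these points $\mathcal I$ cuts out $M_1$, and the fibers of $\pi$ are connected. Hence
\begin{equation}\label{good}
\begin{gathered}
\text{\em a fiber over $Y^\circ$ that meets $M_1$ is contained in $M_1$,}\\
\text{\em and $T_{X/X_1}$ is globally generated on it.}
\end{gathered}
\end{equation}

\begin{lemma}\label{open}
The set $Y^\circ$ contains $\cO$.
\end{lemma}

\begin{proof}
Fix $p\in\cO$ and $\zeta\in F_p$, and let $\zeta_1$ be the image of $\zeta$ in $T^*X_1$. The restriction of $h\in\fa_p\subset A_2$ to $M_1$ is constant on the compact characteristic leaves. So it descends to a formal function $\bar h$ at $\zeta_1$, and $h\mapsto\bar h$ preserves brackets. The field $V_h$ is tangent to the $H$-orbit of $\zeta$, which is the characteristic leaf. So $V_{\bar h}$ vanishes at $\zeta_1$.

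The resulting representation of $\fa_p$ on the tangent space of $T^*X_1$ at $\zeta_1$ has a filtration with quotients
$$T(F/H),\qquad T_p\cO,\qquad\cS,\qquad T^*(F/H).$$
It is trivial on each of them; for $\cS$ this is Lemma \ref{triv}. Since $\fa_p$ is semisimple, the representation is trivial. Formal vector fields vanishing to second order form a pronilpotent algebra, so $V_{\bar h}=0$ and $\bar h=0$.

Let $B'$ be the connected component of $\pi^{-1}(p)\cap M_1$ that contains $F_p$. Then $h$ vanishes on the formal neighborhood of $B'$ in $M_1$, so $\fa_p$ acts on each characteristic leaf in $B'$. In a connected family, the homomorphisms from a semisimple algebra to $H^0(F_1,T_{F_1})$ are all conjugate. So all these actions are transitive.

The functions $h\in\fa_p$ therefore cut out $M_1$ along $B'$. They vanish on the connected fiber $\pi^{-1}(p)$, so this fiber equals $B'$. By the theorem on formal functions they lie in the completion of $\mathcal I$ at $p$. Hence $p\in Y^\circ$.
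\end{proof}

\begin{lemma}\label{lines}
The bundle $\tau_*T_{X/X_1}$ is trivial on $\ell\times\{x'\}$ for every $x'\in X'$ and every translate $\ell$ of a one-dimensional Schubert variety in $G/Q$.
\end{lemma}

\begin{proof}
Suppose not. By Grothendieck's theorem, the flag bundle $\tau$ is given over $\ell\times\{x'\}$ by a nontrivial cocharacter of $\operatorname{Aut}^0(F_1)$. An extremal fixed point of this cocharacter gives a section $f_0:\PP^1\to X$ with $\deg f_0^*T_{X/X_1}<0$. Put $n_1=\dim G/Q$. The class of $\ell$ is indecomposable, so $-K_{G/Q}\cdot\ell\leq n_1+1$ by bend and break. Hence $-K_X\cdot f_0\leq n_1$.

Let $r:X\to G/Q$ be the projection. Let $\Xi\subset X\times G/Q$ be the closure of the set of pairs $(f(0),r(f(\infty)))$, where $f$ runs over the deformations of $f_0$. All these curves are free, since $T_X$ is nef. Allowing for reparametrization, we get
$$\dim\Xi\leq n-K_X\cdot f_0-1<n+n_1 .$$

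By Serre duality, the annihilator of the image of $H^0(f^*T_X)$ in $T_{f(0)}X\oplus T_{f(\infty)}X$ consists of the pairs $(\nu(0),-\nu(\infty))$ with $\nu\in H^0(f^*T^*X)$. Let $\Lambda$ be the conormal variety of $\Xi$, with the sign of the second covector reversed. Its general point is then a pair $(\nu(0),\nu_1)$, where
$$\nu\in H^0(f^*T^*X),\qquad\nu(\infty)=r^*\nu_1,\qquad\nu\neq0 .$$
Here $\nu$ has no zeros, because $f^*T_X$ is nef, so $\nu_1\neq0$. The complete curve $\nu(\PP^1)\subset M$ lies in a fiber of $\pi$, so $\pi(\nu(0))=\pi(r^*\nu_1)$.

The restriction of $\pi$ to $r^*T^*(G/Q)$ is proper and factors through the spectrum of $\C[T^*(G/Q)]$. This spectrum is thus finite over $Y$, and it is also finite over $\g^*$. So Lemma \ref{dim} applies to $\Lambda$. The closure of the set of covectors $\nu_1$ is a nonzero $G$-stable cone in $T^*(G/Q)$. It therefore contains the only $B$-stable line, namely the root space $\g_\theta$ over the base point.

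Now let $b\in W_1$ be the $B$-fixed point used in Lemma \ref{prod}. The contact form of $Z$ determines a $B$-stable line of covectors on $X_1$ at $x$, of weight $\theta$. The torus acts trivially on $X'$, so this line is $\g_\theta\subset T^*(G/Q)$. Its nonzero elements pull back to points of $\widehat W$. Hence $\pi$ maps the nonzero elements of $r^*\g_\theta$ into $\cO$.

By Lemma \ref{open}, a general curve $\nu(\PP^1)$ then lies in a fiber over $Y^\circ$. It meets $M_1$ at $\nu(\infty)$. So \eqref{good} gives $\deg f^*T_{X/X_1}\geq0$, a contradiction.
\end{proof}

We can now prove the Main Theorem, by induction on $n$. A vector bundle on $G/Q$ that is trivial on all translates of the one-dimensional Schubert varieties is trivial \cite{Pan}. So by Lemma \ref{lines}, the bundle of Lie algebras $\tau_*T_{X/X_1}$ is pulled back from $X'$. Since $X$ is its bundle of parabolic subalgebras of a fixed type, we obtain
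$$X\cong G/Q\times X'',$$
where $X''$ is an $F_1$-bundle over $X'$ and $\dim X''<n$.

The bundle $S^mT_{X''}$ is globally generated, being a quotient of a restriction of $S^mT_X$. A nef bundle is big exactly when its top Segre number is positive, and this number is multiplicative for products. So $T_{X''}$ is big, unless $X''$ is a point. By induction $X''$ is a K\"ahler C-space, and hence so is $X$. \qed

\end{document}
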